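\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[mathscr]{eucal}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\HP}{\mathsf{HP}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\op}{\mathrm{op}}

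\title[The Betti lattice of a category of matrix factorizations]{Non-commutative Hodge structures: the Betti lattice of a category of matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a smooth and proper differential $\Z/2$-graded category over $\C$ we attach a sheaf of abelian groups inside the horizontal sections of the canonical connection on its periodic cyclic homology. It is generated by Laplace integrals of Chern characters of families of objects with scalar curvature. For the matrix factorizations of any function with proper critical locus we prove that it is a full lattice, equal to the topological K-theory of vanishing cycles modulo torsion. For an isolated singularity this is the Milnor lattice. The comparison theorems of Shklyarov and Efimov thereby extend from the de Rham data to the integral Betti data.
\end{abstract}

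\maketitle
\tableofcontents

\section{Introduction}

A non-commutative Hodge structure in the sense of Katzarkov, Kontsevich and Pantev \cite{KKP} has two layers. The de Rham data consist of a bundle on a disk, with coordinate $u$, and a meromorphic connection. The Betti data consist of a rational local system embedded in the horizontal sections of that connection. The periodic cyclic homology $\HP(\cD)$ of a smooth and proper differential $\Z/2$-graded (dg) category $\cD$ is expected to carry both. One also expects that, for categories of geometric origin, both reproduce the structures known from geometry.

For the de Rham data this is well understood. Shklyarov \cite{S1} wrote down the connection $\nabla$ on $\HP(\cD)$. For a polynomial $w$ on $X=\C^k$ whose only critical point is the origin, with $w(0)=0$, he found an isomorphism
\begin{equation}\label{dR}
\HP(\MF(X,w))\cong H^*\big(X,(\Omega_X((u)),-dw+ud)\big),
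\end{equation}
where $\MF(X,w)$ is the category of matrix factorizations. It respects the $\C[[u]]$-lattices and turns $\nabla$ into
\begin{equation}\label{nablaw}
\nabla^w=\frac{d}{du}+\frac{w}{u^2}-\frac{r}{2u}\qquad\text{on $r$-forms.}
\end{equation}
Efimov \cite{Ef} extended (\ref{dR}) to all smooth quasi-projective $X$ and all $w$ without non-zero critical values. Recently Chen \cite{Ch} proved that $\nabla$ is regular singular, with quasi-unipotent monodromy, for every smooth and proper $\cD$.

The Betti data are singled out in \cite{S1} as the main difficulty, and are not treated there. By a theorem of Sabbah \cite{Sab}, the right-hand side of (\ref{dR}) corresponds to the vanishing cohomology of $w$ under the Riemann--Hilbert correspondence, so a lattice can be transported to the left-hand side. This does not say whether dg functors preserve that lattice, or how to find it from the category. In the $\Z$-graded case the accepted candidate is Blanc's topological K-theory \cite{Bl}, which comes from the topology of moduli of objects (cf.\ \cite[Section 2.2.6]{KKP}). For matrix factorizations, however, this invariant and its $\ell$-adic analog give only the monodromy-invariant part of the vanishing cohomology \cite{BRTV,BD,PT}. For homogeneous $w$ that part was compared with cyclic homology by Brown and Walker \cite{BW3}. Already for $w=y^3$ it vanishes rationally, while $\HP$ has rank two.

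We propose to let the objects in a family be \emph{curved}. Let $S$ be a smooth affine variety with a function $g$. A family of objects of $\cD$ with curvature $g$ is a perfect module $E$ over $\cD\otimes\MF(S,g)$. Its Chern character is a twisted de Rham class on $S$ with values in $\HP(\cD)$. Take a K-homology cycle $\gamma$ in $S$ on which $g\geq0$ and on whose boundary $g>0$. The integral
\[
\int_\gamma e^{-g/u}\,\ch(E),
\]
suitably normalized and understood asymptotically as $u\to0$, is a horizontal section of $\HP(\cD)$. We call it a \emph{period} of $\cD$. Letting $\arg u$ vary, we obtain a subsheaf $\Lambda(\cD)$, generated by the periods, of the sheaf $\Sol(\cD)$ of horizontal sections on the circle of directions. It is defined uniformly in $\cD$ and is preserved by all dg functors. Families with $g=0$ are the ones that underlie topological K-theory. The others are responsible for the rest of the monodromy, and for the values of the Gamma function that enter the geometric lattice.

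On the geometric side, let $\cH^*(X,w)$ and $\cK^*(X,w)$ be the local systems on the circle formed by the complex cohomology and the topological K-theory of the pairs
\[
\big(w^{-1}(e^{i\theta}\R_{\geq0}),\,w^{-1}(e^{i\theta}\R_{>0})\big),
\]
with the monodromy on the odd parts multiplied by $-1$. The fiber of $\cH^*(X,w)$ is the vanishing cohomology of $w$. Our main result is

\begin{theorem}\label{main}
Let $X$ be a smooth quasi-projective complex variety, and let $w$ be a regular function whose critical locus is proper and lies in $w^{-1}(0)$. Then the isomorphism (\ref{dR}), followed by the Laplace integrals $(2\pi iu)^{-r/2}\int e^{-w/u}\omega$ of $r$-forms $\omega$, defines an isomorphism of local systems
\[
\per:\Sol(\MF(X,w))\longrightarrow\cH^*(X,w),
\]
and
\[
\per\big(\Lambda(\MF(X,w))\big)=\ch\,\cK^*(X,w).
\]
In particular, $\Lambda(\MF(X,w))\otimes_\Z\C=\Sol(\MF(X,w))$.
\end{theorem}

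Properness of the critical locus is the condition that makes $\MF(X,w)$ smooth and proper. The other condition is harmless, since removing the other critical fibers does not change the category. Nothing is assumed about the monodromy, and no homogeneity is needed. In the setting of \cite{S1} the theorem says that $\Lambda$ is the integral cohomology of the Milnor fiber, placed in the Gauss--Manin system by oscillatory integrals over Lefschetz thimbles.

Part of the argument applies to arbitrary categories.

\begin{theorem}\label{pairing}
For every smooth and proper $\cD$, the canonical pairing $\HP(\cD)\otimes\HP(\cD^\op)\to\C((u))$ takes integer values on $\Lambda(\cD)\otimes\Lambda(\cD^\op)$. Suppose that $\cD$ is an admissible subcategory of $\Perf\,\MF(X,w)$, with $(X,w)$ as in Theorem \ref{main}. Then $\Lambda(\cD)$ is a local system of lattices, $\Lambda(\cD)\otimes_\Z\C=\Sol(\cD)$, and the pairing is unimodular.
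\end{theorem}

The proofs rest on three facts.

First, the Laplace integral of the Chern character of a matrix factorization is a topological index. We obtain this by reading the Chern--Weil formula of Brown and Walker \cite{BW1} as the character of one of Quillen's superconnections \cite{Q}. Topological K-classes of matrix factorizations were introduced by Buchweitz and van Straten \cite{BvS} and by Brown \cite{Br}, and studied for global models by Shoemaker \cite{Sho}; see also \cite{Loc}. For isolated singularities they were related to the Brieskorn lattice in \cite{BW2}.

Second, a family is in general only a direct summand of a matrix factorization, and an obstruction in negative K-theory can prevent it from being a factorization itself. We show that the obstruction disappears near the zero section after one Kn\"orrer stabilization.

Third, the points of $X$ form a family with curvature $-w$. By Poincar\'e duality its periods exhaust the lattice.

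We do not prove that the periods span $\Sol(\cD)$ for every smooth and proper $\cD$. This is the $\Z/2$-graded counterpart of Blanc's lattice conjecture. Nor do we make any claim about the opposedness axiom of \cite{KKP}; for $\MF(X,w)$, Theorem \ref{main} turns it into a question about the geometric structure.

\medskip
{\bf Organization of the paper.} Section \ref{sec:laplace} contains the topological and analytic preliminaries. The sheaf $\Lambda(\cD)$ is defined in section \ref{sec:periods}, and the two theorems are proved in section \ref{sec:mf}. Section \ref{sec:appl} gives consequences and an example. The proofs of the auxiliary statements are in the appendices.

\medskip
{\bf Conventions.} The ground field is $\C$. Dg categories are $\Z/2$-graded, and each is Morita equivalent to a dg algebra. A \emph{functor} $\cD\to\cD'$ is a dg quasi-functor from $\cD$ to the category $\Perf\,\cD'$ of perfect modules. Homology and topological K-theory are regarded as $\Z/2$-graded, and $\pm$ stands for a sign that depends only on parities and orientations.

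A \emph{model} $(X,w)$ is a smooth quasi-projective variety with a regular function whose critical locus lies in $w^{-1}(0)$. It is \emph{compact} if the critical locus is proper. The product of two models is $(X\times X',w+w')$.

\section{Vanishing cycles and Laplace integrals}\label{sec:laplace}

\subsection{Horizontal sections of a formal connection}

Let $\cA$ be the following sheaf on the circle of directions at $u=0$. Its stalk at $\theta$ consists of the holomorphic functions of moderate growth on small sectors around $\arg u=\theta$, modulo those that are $O(u^N)$ for all $N$. The derivation $d/du$ acts on $\cA$ with kernel $\C$.

Let $a_0,a_1,\ldots$ be bounded holomorphic functions on one such sector. On a smaller sector there is a function $a$ with $a-\sum_{j<N}u^ja_j=O(u^N)$ for all $N$. As in the Borel--Ritt theorem, one takes
\[
a=\sum_ju^ja_j\big(1-\exp(-\epsilon_je^{i\theta}/u)\big)
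\]
with $\epsilon_j>0$ decreasing fast enough. The class of $a$ in $\cA_\theta$ is unique, and we denote it by $\sum u^ja_j$. In particular, $\cA$ is a sheaf of $\C((u))$-algebras.

For a finite-dimensional $\C((u))$-space $H$ with a connection $\nabla$, put
\[
\Sol(H)=\ker\big(\nabla:H\otimes_{\C((u))}\cA\to H\otimes_{\C((u))}\cA\big).
\]
If $\nabla$ is regular singular, then $H=H_0((u))$ and $\nabla=d/du+M/u$ for a constant matrix $M$. In this case $\Sol(H)=u^{-M}H_0$ is a local system of rank $\dim H$. It is the sheaf of horizontal sections of the unique convergent model of $H$.

\subsection{Vanishing pairs}

By a \emph{cone} we mean a closed ray, or a closed sector of angle less than $\pi$, with vertex $0\in\C$. For a model $(X,w)$ and a cone $\Sigma$, consider the pair of semialgebraic sets
\[
V_\Sigma(X,w)=\big(w^{-1}(\Sigma),\,w^{-1}(\Sigma\setminus0)\big).
\]
We write $V_\theta$ if $\Sigma=e^{i\theta}\R_{\geq0}$. Let $\phi_w$ be the functor of vanishing cycles.

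\begin{lemma}\label{pairs}
We have $H^j(V_\Sigma(X,w);\Z)=H^{j-1}(w^{-1}(0),\phi_w\Z)$. An inclusion of cones induces isomorphisms in homology, cohomology, K-homology and K-theory.
\end{lemma}
\noindent{\bf Proof.} See section \ref{pf:pairs}. \hfill$\Box$

\medskip

Hence $H^*(V_\theta;\C)$, $K^*(V_\theta)$ and $K_*(V_\theta)$ form local systems on the circle. We twist their odd parts by the rank one local system of branches of $(2\pi iu)^{1/2}$, and denote the results by $\cH^*(X,w)$, $\cK^*(X,w)$ and $\cK_*(X,w)$. In local arguments a branch is fixed and the twist is ignored.

The Chern characters $\ch:K^*\to H^*(-;\Q)$ and $\ch:K_*\to H_*(-;\Q)$ are multiplicative, are rational isomorphisms, and satisfy $\langle\ch\,\xi,\ch\,\gamma\rangle=\langle\xi,\gamma\rangle\in\Z$. Our pairs have finite homotopy type, so $K^*\to\Hom(K_*,\Z)$ is onto by the universal coefficient theorem. Therefore
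\begin{equation}\label{uct}
\ch\,\cK^*(X,w)=\{a\in\cH^*(X,w)\ :\ \langle a,\ch\,\gamma\rangle\in\Z\ \text{ for all }\gamma\in\cK_*(X,w)\}.
\end{equation}

The product of the pairs $V_\theta(X,w)$ and $V_\theta(X',w')$ lies in $V_\theta(X\times X',w+w')$. This gives cross products $\gamma\times\gamma'$. The product of $V_0(X,w)$ and $V_0(X,-w)$ also lies in $(X\times X,X\times X\setminus\Delta)$, where $\Delta$ is the diagonal. Let $\tau$ be the class in the K-theory of the latter pair defined by a locally free resolution of $\cO_\Delta$. It is a Thom class of the diagonal \cite{AH}.

\begin{lemma}\label{duality}
If $(X,w)$ is compact, the slant product $\gamma'\mapsto\tau/\gamma'$ is an isomorphism $K_*(V_0(X,-w))\to K^*(V_0(X,w))$.
\end{lemma}
\noindent{\bf Proof.} See section \ref{pf:duality}. \hfill$\Box$

\subsection{Laplace integrals}

Let $(S,g)$ be an affine model, and let $H(S,g)$ be the cohomology of $(\Omega(S)((u)),-dg+ud)$ with the connection (\ref{nablaw}). We compute homology with compact semialgebraic chains. Smooth forms can be integrated over such chains, and Stokes' formula holds \cite{He}.

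Let $c=\sum_rc_r$ be a relative cycle of $V_\Sigma(S,g)$, with $\dim c_r=r$. Let $\omega=\sum_{r,j}u^j\omega_{r,j}$, with $\omega_{r,j}\in\Omega^r(S)$. If $\theta$ makes an acute angle with every ray of $\Sigma$, then $|e^{-g/u}|\leq1$ on $c$ for $\arg u$ close to $\theta$. So we may define
\[
L_c(\omega)=\sum_r(2\pi iu)^{-r/2}\sum_ju^j\int_{c_r}e^{-g/u}\omega_{r,j}\ \in\ \cA_\theta .
\]

\begin{lemma}\label{laplace}
$L$ descends to a pairing of $H_*(V_\Sigma(S,g);\C)$ with $H(S,g)$, which is $\C((u))$-linear in the second argument. It satisfies
\[
\frac{d}{du}L_c(\omega)=L_c(\nabla^g\omega),\qquad L_{c\times c'}(\omega\wedge\omega')=L_c(\omega)L_{c'}(\omega').
\]
\end{lemma}
\noindent{\bf Proof.} See section \ref{pf:laplace}. \hfill$\Box$

\medskip

Taking for $\Sigma$ the sector between two nearby rays, we see that $L$ is compatible with parallel transport in $\theta$.

\section{Periods of dg categories}\label{sec:periods}

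\subsection{Results on cyclic homology that we use}\label{facts}

We need the following five facts.

\smallskip
(1) The pair $(\HP(\cD),\nabla)$ is Morita invariant, and functors induce horizontal maps \cite{S1,Ef}. An object $E\in\Perf\,\cD$ is a functor $\C\to\cD$. Its Chern character $\ch(E)$ is the image of $1\in\HP(\C)=\C((u))$, and so is horizontal. We put $\Sol(\cD)=\Sol(\HP(\cD))$.

\smallskip
(2) The K\"unneth map $\HP(\cD)\otimes_{\C((u))}\HP(\cD')\to\HP(\cD\otimes\cD')$ is natural, associative and commutative \cite[Chapter 4]{Lod}, and it is horizontal \cite{S2}. It is bijective if $\cD$ has finite-dimensional Hochschild homology, for instance if $\cD$ is smooth and proper. Indeed, on $u$-adically completed tensor products of complexes it is a quasi-isomorphism by the Eilenberg--Zilber theorem. The perturbation lemma replaces the complex of $\cD$ by one of finite rank over $\C[[u]]$, and then no completion is needed.

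\smallskip
(3) For a model $(X,w)$, let $\MF(X,w)$ be the derived dg category of coherent matrix factorizations. If $X$ is affine, it is equivalent to the category of finitely generated projective modules $E=E_0\oplus E_1$ with an odd endomorphism $\delta$ such that $\delta^2=w$. The category $\MF(X,w)$ is smooth, and it is proper if the model is compact. Its opposite is equivalent to $\MF(X,-w)$. The external product
\[
\boxtimes:\MF(X,w)\otimes\MF(X',w')\to\MF(X\times X',w+w')
\]
is a Morita equivalence. See \cite{Pr,LS}. We also write $\boxtimes$ for the resulting product on $\HP$.

\smallskip
(4) For every model there is a natural horizontal isomorphism (\ref{dR}), which we denote by $I$. The connection is regular singular, and its rank is the total dimension of $H^*(w^{-1}(0),\phi_w\C)$ \cite[Theorems 1.1 and 1.3]{Ef}. Our signs are those of \cite{S1,BW1}.

\smallskip
(5) Let $(E,\delta)$ be a projective factorization on an affine model, and let $\nabla_0$ be an even algebraic connection on $E$. Then, by \cite{BW1},
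\begin{equation}\label{CW}
I(\ch(E))=\str\exp\big(-u\nabla_0^2-[\nabla_0,\delta]\big).
\end{equation}

\begin{lemma}\label{mult}
For affine models, $I(x\boxtimes x')=I(x)\wedge I(x')$.
\end{lemma}
\noindent{\bf Proof.} See section \ref{pf:mult}; compare \cite{S2} for isolated singularities. \hfill$\Box$

\subsection{Integration on a model}

For an affine model $(S,g)$ and a local section $\gamma$ of $\cK_*(S,g)$, put
\[
P_\gamma=L_{\ch\,\gamma}\circ I:\ \HP(\MF(S,g))\to\cA .
\]
If $q:(S',g\circ q)\to(S,g)$ is a smooth morphism of affine models, then $P_{q_*\gamma}=P_\gamma\circ q^*$.

For an arbitrary model $(X,w)$, choose an affine space bundle $\pi:\widetilde X\to X$ with $\widetilde X$ affine \cite{J}. It induces homotopy equivalences $V_\Sigma(\widetilde X,w\pi)\to V_\Sigma(X,w)$, so homology classes lift uniquely to $\widetilde X$. We define $L_c$ and $P_\gamma$ on $X$ by pulling back to $\widetilde X$. The choice of $\pi$ is immaterial, since two choices are dominated by their fiber product. Lemmas \ref{laplace} and \ref{mult} give, for all models,
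\begin{equation}\label{Pprops}
\frac{d}{du}P_\gamma(x)=P_\gamma(\nabla x),\qquad P_{\gamma\times\gamma'}(x\boxtimes x')=\pm P_\gamma(x)P_{\gamma'}(x').
\end{equation}

Extend $L_c\circ I$ to $\HP(\MF(X,w))\otimes\cA$ by $\cA$-linearity. On a horizontal section it takes a constant value. This defines the morphism of local systems in Theorem \ref{main}:
\[
\per:\Sol(\MF(X,w))\to\cH^*(X,w),\qquad\langle\per(\sigma),c\rangle=L_c(I\sigma).
\]

\subsection{Families with curvature}

Let $\cD$ be smooth and proper. A \emph{family of objects of $\cD$} over an affine model $(S,g)$ is an object $E\in\Perf(\cD\otimes\MF(S,g))$. By (2), we may view $\ch(E)$ as an element of $\HP(\cD)\otimes\HP(\MF(S,g))$. The \emph{period} of $E$ over $\gamma\in\cK_*(S,g)$ is
\[
[E,\gamma]=(1\otimes P_\gamma)\,\ch(E)\ \in\ \HP(\cD)\otimes\cA .
\]
It is horizontal by (1), (2) and (\ref{Pprops}). So $[E,-]$ is a morphism of sheaves $\cK_*(S,g)\to\Sol(\cD)$. We define
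\[
\Lambda(\cD)\subset\Sol(\cD)
\]
to be the sum of the images of these morphisms, over all $(S,g)$ and $E$. When $\Sol(\cD)$ is a local system, so is $\Lambda(\cD)$. This is always the case by \cite{Ch}, but we shall need it only where it follows from (4).

\begin{proposition}\label{formal}
a) A functor $\Phi:\cD\to\cD'$ maps $\Lambda(\cD)$ to $\Lambda(\cD')$.

b) $\Lambda(\cD)$ contains $\ch(E)$ for every $E\in\Perf\,\cD$.

c) The K\"unneth map sends $\Lambda(\cD)\otimes\Lambda(\cD')$ to $\Lambda(\cD\otimes\cD')$.
\end{proposition}
\noindent{\bf Proof.} Naturality of the K\"unneth map gives $\Phi_*[E,\gamma]=[(\Phi\otimes1)E,\gamma]$, which is a). For b), take $S$ to be a point and $g=0$. For c), let $E$ and $E'$ be families over $(S,g)$ and $(S',g')$. Their external product is a family over $(S\times S',g+g')$, and its Chern character is the product of $\ch(E)$ and $\ch(E')$. By (\ref{Pprops}), its period over $\gamma\times\gamma'$ is $\pm[E,\gamma]\otimes[E',\gamma']$. \hfill$\Box$

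\section{The periods of matrix factorizations}\label{sec:mf}

\subsection{Integrality}

Let $(E,\delta)$ be a locally free factorization on a model $(Y,f)$. The map $\delta:E_0\to E_1$ is invertible where $f\neq0$. It therefore defines a difference class
\[
\xi(E)=[E_0,E_1,\delta]\in K^0(V_\theta(Y,f)).
\]

\begin{proposition}\label{index}
$\per(\ch(E))=\ch\,\xi(E)$. Equivalently, $P_\gamma(\ch(E))=\langle\xi(E),\gamma\rangle$ for all $\gamma\in\cK_*(Y,f)$.
\end{proposition}
\noindent{\bf Proof.} See section \ref{pf:index}. \hfill$\Box$

\medskip

An object of $\Perf\,\MF(Y,f)$ is only a direct summand of a factorization in the homotopy category. To handle such objects we use the Kn\"orrer factorization $\mathsf K$ on $(\C^2,zz')$. It has rank $(1|1)$, and its two maps are $z$ and $z'$.

\begin{lemma}\label{split}
Let $(Y,f)$ be an affine model and $E'\in\Perf\,\MF(Y,f)$. There is an \'etale morphism $q:U\to Y\times\C^2$, with $U$ affine, which is an isomorphism over $Y\times0$ and for which $q^*(E'\boxtimes\mathsf K)$ is isomorphic to a projective factorization of finite rank.
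\end{lemma}
\noindent{\bf Proof.} See section \ref{pf:split}. \hfill$\Box$

\begin{corollary}\label{integral}
Let $(Y,f)$ be any model. Then $P_\gamma(\ch(E'))\in\Z$ for all $E'\in\Perf\,\MF(Y,f)$ and all $\gamma\in\cK_*(Y,f)$. In particular, $\Lambda(\C)=\Z$.
\end{corollary}
\noindent{\bf Proof.} We may assume that $Y$ is affine. Fix a direction $\theta$. The disks
\[
D_\rho=\{(z,z'):z'=e^{i\theta}\bar z,\ |z|\leq\rho\}
\]
define a class $\kappa\in K_0(V_\theta(\C^2,zz'))$ which does not depend on $\rho>0$. The restriction of $\xi(\mathsf K)$ to $(D_\rho,\partial D_\rho)$ is a Bott generator. So $P_\kappa(\ch(\mathsf K))=\pm1$ by Proposition \ref{index}, and (\ref{Pprops}) gives
\[
P_\gamma(\ch(E'))=\pm P_{\gamma\times\kappa}(\ch(E'\boxtimes\mathsf K)).
\]

Take $q$ as in Lemma \ref{split}, and let $G$ be a projective factorization isomorphic to $q^*(E'\boxtimes\mathsf K)$. The class $\gamma$ is carried by a compact set $C\subset Y$. Since $q$ is a local homeomorphism, its section over $C\times0$ extends continuously to $C\times D_\rho$ for small $\rho$. Hence $\gamma\times\kappa=q_*\gamma_U$ for a class $\gamma_U$ on the model $(U,(f+zz')\circ q)$. Therefore
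\[
P_{\gamma\times\kappa}(\ch(E'\boxtimes\mathsf K))=P_{\gamma_U}(\ch(G))=\langle\xi(G),\gamma_U\rangle\in\Z .
\]
This also shows that $\Lambda(\C)\subset\Z$, and $1\in\Lambda(\C)$ by Proposition \ref{formal} b). \hfill$\Box$

\subsection{The family of points}

The function $w(x)-w(y)$ vanishes on the diagonal of $X\times X$. So $\cO_\Delta$, placed in even degree with zero differential, is a coherent factorization of it.

\begin{proposition}\label{diag}
For $\gamma\in K_*(V_0(X,w))$ and $\gamma'\in K_*(V_0(X,-w))$,
\[
P_{\gamma\times\gamma'}(\ch(\cO_\Delta))=\langle\tau,\gamma\times\gamma'\rangle .
\]
\end{proposition}
\noindent{\bf Proof.} See section \ref{pf:diag}. \hfill$\Box$

\subsection{Proof of Theorem \ref{main}}

Put $\cD=\MF(X,w)$. All the sheaves involved are local systems, so we may work at $\theta=0$.

By (3), a family $E$ over $(S,g)$ is the same as an object of $\Perf\,\MF(X\times S,w+g)$. For $\gamma\in\cK_*(X,w)$ and $\gamma'\in\cK_*(S,g)$, formula (\ref{Pprops}) gives
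\begin{equation}\label{key}
\langle\per[E,\gamma'],\ch\,\gamma\rangle=\pm(P_\gamma\otimes P_{\gamma'})\,\ch(E)=\pm P_{\gamma\times\gamma'}(\ch(E)).
\end{equation}
This is an integer by Corollary \ref{integral}. So $\per(\Lambda(\cD))\subset\ch\,\cK^*(X,w)$ by (\ref{uct}).

Now let $(S,g)=(\widetilde X,-w\pi)$, and let $E$ be the pullback of $\cO_\Delta$ to $X\times\widetilde X$. By (\ref{key}) and Proposition \ref{diag},
\[
\per[E,\gamma']=\pm\,\ch(\tau/\gamma').
\]
By Lemma \ref{duality}, the classes $\tau/\gamma'$ exhaust $\cK^*(X,w)$. Hence $\per(\Lambda(\cD))=\ch\,\cK^*(X,w)$.

In particular, the $\C$-linear map $\per$ is onto. Its source and target have the same rank, by (4) and Lemma \ref{pairs}. So it is an isomorphism. \hfill$\Box$

\subsection{Proof of Theorem \ref{pairing}}

The canonical pairing is the K\"unneth map followed by the map induced by the functor $\Hom:\cD\otimes\cD^\op\to\C$ (cf.\ \cite{S3}). By Proposition \ref{formal} it sends $\Lambda(\cD)\otimes\Lambda(\cD^\op)$ to $\Lambda(\C)$, and $\Lambda(\C)=\Z$ by Corollary \ref{integral}. This is the first assertion.

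Let $\cB=\MF(X,w)$ and $\cB'=\MF(X',w')$, where both models are compact. We claim that
\begin{equation}\label{kunneth}
\Lambda(\cB)\otimes_\Z\Lambda(\cB')\to\Lambda(\cB\otimes\cB')
\end{equation}
is an isomorphism. By Theorem \ref{main} and (\ref{uct}), the left-hand side is the subsheaf of $\Sol(\cB)\otimes\Sol(\cB')=\Sol(\cB\otimes\cB')$ on which all the functionals $P_\gamma\otimes P_{\gamma'}$ are integral. The value of such a functional on a period $[E,\gamma'']$ of $\cB\otimes\cB'$ is $\pm P_{\gamma\times\gamma'\times\gamma''}(\ch(E))$. This is an integer by Corollary \ref{integral}, and the claim follows.

Let $\cD$ be admissible in $\Perf\,\cB$. The inclusion has a left inverse, so $\cD$ is a retract of $\cB$, and $\cD^\op$ is a retract of $\cB^\op\simeq\MF(X,-w)$. Hence $\Lambda(\cD)$ is a direct summand of $\Lambda(\cB)$, and likewise for the opposite categories. Moreover, the maps
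\[
\Lambda(\cD)\otimes_\Z\C\to\Sol(\cD),\qquad\Lambda(\cD)\otimes_\Z\Lambda(\cD^\op)\to\Lambda(\cD\otimes\cD^\op)
\]
are retracts of isomorphisms, and so are isomorphisms.

Finally, the diagonal bimodule and the functor $\Hom$ exhibit $\cD^\op$ as the dual of $\cD$. By (2), the Chern character of the diagonal bimodule is therefore the tensor inverse to the canonical pairing. It lies in $\Lambda(\cD\otimes\cD^\op)=\Lambda(\cD)\otimes\Lambda(\cD^\op)$. So the pairing and its inverse are both integral. \hfill$\Box$

\section{Applications of Theorem \ref{main}}\label{sec:appl}

The first consequence can be stated without reference to periods. It follows from Theorem \ref{main} and Proposition \ref{formal} a).

\begin{corollary}\label{functors}
Let $(X,w)$ and $(X',w')$ be compact models. For every functor $\MF(X,w)\to\MF(X',w')$, the induced map of twisted de Rham cohomology corresponds, under Laplace integration, to a morphism of local systems
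\[
\cK^*(X,w)/\mathrm{torsion}\to\cK^*(X',w')/\mathrm{torsion}.
\]
In particular, the twisted de Rham cohomology, together with its connection, its $\C[[u]]$-lattice and its integral structure, is a Morita invariant of $\MF(X,w)$.
\end{corollary}

Similarly, the Chern character of any object of $\Perf\,\MF(X,w)$ lies both in the $\C[[u]]$-lattice and in the integral lattice. This is an integral form of the remark in the abstract of \cite{Ef} that Chern characters are Hodge classes.

Let us return to the setting of \cite{S1}, where $X=\C^k$ and the origin is the only critical point. The integral cohomology of $V_\theta$ is then free and concentrated in degree $k$. It equals $\widetilde H^{k-1}(F;\Z)$, where $F$ is the Milnor fiber, and the Chern character identifies $K^*(V_\theta)$ with this group. We obtain

\begin{corollary}\label{milnor}
For such a polynomial $w$, a horizontal section $\sigma$ of $\HP(\MF(\C^k,w))$ belongs to $\Lambda(\MF(\C^k,w))$ if and only if
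\[
(2\pi iu)^{-k/2}\int_c e^{-w/u}\,I(\sigma)\ \in\ \Z
\]
for every class $c\in H_k(V_\theta;\Z)$, that is, for all integral combinations of Lefschetz thimbles. Thus $\Lambda(\MF(\C^k,w))$ is the Milnor lattice $\widetilde H^{k-1}(F;\Z)$, with its monodromy multiplied by $(-1)^k$.
\end{corollary}

In this case $\cO_\Delta$ is the diagonal bimodule up to a shift \cite{Dy}. By Proposition \ref{diag}, the pairing of Theorem \ref{pairing} is then dual, up to sign, to the intersection pairing between the thimbles of $w$ and those of $-w$, which is the Seifert form. It was explained in \cite[Section 5]{S1} how the category determines the Steenbrink Hodge filtration \cite{SS} up to a shift. The weight filtration is determined by the monodromy, and Corollary \ref{milnor} supplies the integral structure. So we recover the whole integral mixed Hodge structure, up to a Tate twist.

Here is the simplest example. Let $w=y^n$, and take $S=\C$ with $g=-s^n$. The family of points is the factorization $y^n-s^n=ab$ with $a=y-s$. By (\ref{CW}), its Chern character is
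\[
\pm\,da\wedge db=\pm\,n\sum_{j=1}^{n-1}y^{j-1}s^{n-1-j}\,dy\wedge ds .
\]
The curvature $g$ is positive on the rays $\zeta\R_{>0}$ with $\zeta^n=-1$. Integrating over the difference of two such rays, we get the periods
\[
\pm\frac{1}{\sqrt{2\pi i}}\sum_{j=1}^{n-1}\big(\zeta_1^{-j}-\zeta_2^{-j}\big)\,\Gamma\Big(1-\frac jn\Big)\,u^{\frac12-\frac jn}\,[y^{j-1}dy].
\]
They generate $\Lambda$. By contrast, a family with $g=0$ yields only Laurent series in $u^{1/2}$, so for odd $n$ all its periods vanish.

We end with a remark on functions with several critical values $t$. If the critical locus is proper, Theorem \ref{main} applies to each of the categories $\MF(X,w-t)$. The geometric structure then also includes Stokes matrices, and these are not determined by the categories. For example, $y^3-3y$ on $\C$ and $y+y^{-1}$ on $\C^*$ both have two non-degenerate critical points, with values $\pm2$. Their categories are therefore equivalent. But their Stokes multipliers, which are the intersection numbers of the two vanishing cycles, have absolute values $1$ and $2$.

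\appendix

\section{Proofs for Section \ref{sec:laplace}}

\subsection{Proof of Lemma \ref{pairs}}\label{pf:pairs}

For a semialgebraic set $A$ and an open semialgebraic subset $j:A'\to A$, put
\[
\cF_{A,A'}=\mathrm{Cone}(\Z_A\to Rj_*\Z_{A'})[-1].
\]
This complex is supported on $A\setminus A'$, and its hypercohomology is $H^*(A,A';\Z)$.

Let $(A,A')=V_\Sigma(X,w)$ and $x\in w^{-1}(0)$. The Milnor tubes $B_\epsilon(x)\cap\{|w|<\eta\}$, with $\eta\ll\epsilon$, form a basis of neighborhoods of $x$. Over $0<|w|<\eta$ such a tube is a fibration with fiber the Milnor fiber $F_x$. The part of $\Sigma\setminus0$ that lies in the disk of radius $\eta$ is contractible. So the stalk of $\cF_{A,A'}$ at $x$ has cohomology $\widetilde H^{*-1}(F_x;\Z)$, for every $\Sigma$.

It follows that an inclusion of cones induces a quasi-isomorphism of the complexes $\cF$. For a ray, $\cF$ is one of the standard descriptions of $\phi_w\Z[-1]$; see \cite[Section 8.6 and Exercise VIII.13]{KS}. This proves the statements on cohomology. A map of pairs of finite homotopy type which is an isomorphism in integral cohomology is a stable equivalence. This gives the remaining statements.

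\subsection{Proof of Lemma \ref{duality}}\label{pf:duality}

Let $Z$ be the critical locus of $w$. It is also the critical locus of $h=\mathrm{Re}\,w$. For $A\subset X$, write $A_\geq$, $A_>$, $A_\leq$, $A_<$ for the parts of $A$ where $h\geq0$, $h>0$, $h\leq0$, $h<0$.

Choose a smooth proper semialgebraic function $\rho:X\to\R_{\geq0}$. Since $Z$ is compact, there is a regular value $r$ of $\rho$ on $h^{-1}(0)\setminus Z$ such that $\rho<r$ on $Z$. For small $\epsilon>0$, the map $(\rho,h)$ is a submersion along $\{\rho=r,\ |h|\leq\epsilon\}$. Therefore
\[
N=\{\rho\leq r,\ |h|\leq\epsilon\}
\]
is a compact manifold with corners. Its boundary consists of $N^\pm=N\cap\{h=\pm\epsilon\}$ and a cylinder joining $\partial N^+$ to $\partial N^-$.

We claim that the inclusions
\begin{equation}\label{chain}
V_0(X,w)\to(X_\geq,X_>)\leftarrow(N_\geq,N_>)\leftarrow(N_\geq,N^+)\to(N,N^+)
\end{equation}
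induce isomorphisms in integral cohomology. For the first three pairs, the complexes $\cF$ of section \ref{pf:pairs} vanish outside $Z$, by the submersion properties. At a point of $Z$ all three have the reduced cohomology of the Milnor fiber as their stalk, by the argument given there. This settles the first two inclusions. The third is a homotopy equivalence, because $h$ is a trivial fibration on $N_>$. Similarly, $N\cap\{h\geq-\eta\}$ is a deformation retract of $N$ for $0<\eta\leq\epsilon$. These compact sets decrease to $N_\geq$, so the claim for the fourth inclusion follows from the continuity of \v Cech cohomology.

Thus the maps (\ref{chain}) are stable equivalences, and so are their analogs for $-w$. The slant product with $\tau$ is defined on the product of $(X_\geq,X_>)$ and $(X_\leq,X_<)$, and it is natural. So the map in the lemma is identified with the slant product
\[
K_*(N_\leq,N^-)\to K^*(N_\geq,N^+).
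\]
Under the last inclusion in (\ref{chain}) and its analog, this is the Poincar\'e--Lefschetz duality isomorphism $K_*(N,N^-)\cong K^*(N,N^+)$ of the manifold $N$, which is K-oriented by $\tau$; see \cite[Chapter 14]{Sw}.

\subsection{Proof of Lemma \ref{laplace}}\label{pf:laplace}

For an $r$-form $\omega$ which is a Laurent polynomial in $u$, put $\widehat\omega=(2\pi iu)^{-r/2}e^{-g/u}\omega$. Let $D=-dg+ud$. Then
\begin{equation}\label{hat}
\widehat{D\omega}=u\,(2\pi iu)^{-1/2}\,d\widehat\omega,\qquad\widehat{\nabla^g\omega}=\frac{d}{du}\,\widehat\omega .
\end{equation}
The integral of $\widehat\omega$ over a compact chain in $g^{-1}(\Sigma\setminus0)$ is exponentially small for $\arg u$ near $\theta$. So $L_c$ vanishes for such chains $c$.

By Stokes' formula and (\ref{hat}), every chain $c$ in $g^{-1}(\Sigma)$ satisfies
\[
L_c(D\omega)=u\,(2\pi iu)^{-1/2}L_{\partial c}(\omega),\qquad L_c(\nabla^g\omega)=\frac{d}{du}L_c(\omega).
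\]
The product formula of the lemma is Fubini's theorem. These three identities extend from Laurent polynomials to Laurent series, because $L_c$ maps $u^N\Omega(S)[[u]]$ to functions that are $O(u^{N-\dim S/2})$. The first identity shows that $L$ descends to relative homology and to cohomology.

\section{Proof for Section \ref{sec:periods}}

\subsection{Proof of Lemma \ref{mult}}\label{pf:mult}

We recall the construction of $I$ for an affine model $(\mathrm{Spec}\,R,f)$ from \cite{Ef,PP}. Let $\cQ$ be the curved dg category of finitely generated projective $\Z/2$-graded $R$-modules with an arbitrary odd endomorphism $\delta$, the curvature being $\delta^2-f$. It contains $\MF(\mathrm{Spec}\,R,f)$. It also contains the curved algebra $(R,-f)$, as the endomorphisms of the object $(R,0)$. The map $I$ is the composition
\[
\HP(\MF(\mathrm{Spec}\,R,f))\to\HP^{\Pi}(\cQ)\xleftarrow{\ \sim\ }\HP^{\Pi}(R,-f)\xrightarrow{\ \varepsilon\ }H(\mathrm{Spec}\,R,f).
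\]
Here $\Pi$ indicates that chains of different lengths are assembled into a direct product, and
\[
\varepsilon(a_0[a_1|\ldots|a_p])=\frac1{p!}\,a_0\,da_1\wedge\ldots\wedge da_p .
\]

On normalized chains the K\"unneth map is $\mathrm{sh}+u\,\mathrm{sh}'$, where $\mathrm{sh}$ is the shuffle product and $\mathrm{sh}'$ is the cyclic shuffle product \cite[Section 4.3]{Lod}. It remains a chain map for curved categories. Indeed, inserting the curvature of one factor at all places of all (cyclic) shuffles produces the same terms as inserting it first and shuffling afterwards. The map is natural for strict functors. The functor $\boxtimes$ is strict on the categories $\cQ$, and it preserves the two subcategories above. It is therefore enough to prove that $\varepsilon$ is multiplicative on cohomology.

Let $\alpha$ and $\beta$ be chains of lengths $p$ and $q$. There are $\binom{p+q}{p}$ shuffles and $(p+q+2)!/(2\,p!\,q!)$ cyclic shuffles, and within each group all terms have the same image under $\varepsilon$. Hence
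\[
\varepsilon\big((\mathrm{sh}+u\,\mathrm{sh}')(\alpha\otimes\beta)\big)=\varepsilon\alpha\wedge\varepsilon\beta\pm\frac u2\,d\varepsilon\alpha\wedge d\varepsilon\beta .
\]
If $\omega$ is a cocycle of the twisted de Rham complex, then
\[
d\omega=u^{-2}(-df+ud)(f\omega)
\]
is a coboundary. So the second term vanishes in cohomology.

\section{Proofs for Section \ref{sec:mf}}

\subsection{Proof of Proposition \ref{index}}\label{pf:index}

After pulling back to $\widetilde Y$ we may assume that $Y$ is affine. Let $c$ be a relative cycle of $V_\theta(Y,f)$. Choose $\nabla_0$ as in (\ref{CW}), and regard it as a connection on the underlying smooth bundle. Consider the superconnection
\[
A=\nabla_0+u^{-1/2}\delta,\qquad A^2=\frac fu+u^{-1/2}[\nabla_0,\delta]+\nabla_0^2 .
\]
Let $\nu$ multiply $r$-forms by $(2\pi i)^{-r/2}$. Multiplication of $r$-forms by $u^{-r/2}$ is an algebra automorphism, so (\ref{CW}) gives
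\begin{equation}\label{super}
L_c(I(\ch(E)))=\int_c\nu\,\str\,e^{-A^2}.
\end{equation}
We deform $A$ in two steps, using the transgression formula \cite{Q}
\[
\frac{d}{dt}\,\str\,e^{-A_t^2}=-d\,\str\big(\dot A_t\,e^{-A_t^2}\big).
\]

Near the support of $\partial c$ the function $f$ does not vanish and has a square root. There $\eta=\delta/\sqrt f$ is an odd involution of $E$. Choose a smooth even connection $\nabla_1$ on $E$ with $[\nabla_1,\eta]=0$ on a neighborhood $O$ of that support. For this, transport a connection from $E_0$ to $E_1$ by $\eta$ and use a partition of unity.

First let $A_t=(1-t)\nabla_0+t\nabla_1+u^{-1/2}\delta$. Then $A_t^2-f/u$ has positive form degree. So the transgression form is $e^{-f/u}$ times a polynomial in $u^{-1/2}$ with smooth coefficients, and its integral over $\partial c$ is exponentially small. We may therefore replace $\nabla_0$ by $\nabla_1$ in (\ref{super}) without changing the class in $\cA_\theta$.

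Next let $A_t=\nabla_1+tu^{-1/2}\delta$. On $O$ we have
\[
A_t^2=\frac{t^2f}{u}+tu^{-1/2}\,d\sqrt f\cdot\eta+\nabla_1^2 .
\]
The three summands commute, and the middle one has square zero. Thus, on $O$, the form $\dot A_te^{-A_t^2}$ is a combination of $\eta\,e^{-\nabla_1^2}$ and $e^{-\nabla_1^2}$ with scalar forms as coefficients. The first of these has zero supertrace because it exchanges $E_0$ and $E_1$. The second has zero supertrace because $\eta$ identifies the curvatures of $E_0$ and $E_1$. So the transgression form vanishes on $O$, and the integral over $c$ does not depend on $t$.

Setting $t=0$, we obtain
\[
L_c(I(\ch(E)))=\int_c\str\exp\Big(\frac{i}{2\pi}\nabla_1^2\Big).
\]
The integrand vanishes on $O$. It is the Chern--Weil representative of the Chern character of $[E_0,E_1,\eta]=[E_0,E_1,\delta]$ in $H^*(Y,O;\C)$. So the right-hand side equals $\langle\ch\,\xi(E),c\rangle$.

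\subsection{Proof of Lemma \ref{split}}\label{pf:split}

Put $R=\cO(Y)$, $R'=R[z,z']$ and $J=(z,z')\subset R'$. Write $E'$ as the image of a homotopy idempotent $e$ on a projective factorization $E$, and let $E''$ be the complementary summand. We shall make $e\boxtimes1$ strictly idempotent, first modulo $J$ and then over the henselization along $J$.

For a graded projective module $P$, let $T_f(P)$ be $P\oplus P[1]$ with the differential $(x,y)\mapsto(y,fx)$. This factorization is contractible, with homotopy $(x,y)\mapsto(0,x)$. For a factorization $(G,\delta)$, the map $\iota:G\to T_f(G)$, $x\mapsto(x,\delta x)$, is closed, and it is split injective as a map of modules.

The factorizations $G'=\mathrm{Cone}(1-e)$ and $G''=\mathrm{Cone}(e)$ are isomorphic in $\Perf\,\MF(Y,f)$ to $E'\oplus E'[1]$ and $E''\oplus E''[1]$. Put $G=G'\oplus G''$, and let $p$ be the projector of $G$ onto $G'$. There is then a homotopy equivalence $a:G\to E\oplus E[1]$ which intertwines $p$ and $e\oplus e[1]$ up to homotopy. Consider
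\[
j=(a,\iota):G\to H_0:=E\oplus E[1]\oplus T_f(G).
\]
This is a homotopy equivalence, and it is split injective as a map of modules. Its cokernel is thus contractible, so $j$ has a closed left inverse $r$. The closed endomorphism $p_0=jpr$ of $H_0$ is a strict idempotent. It satisfies
\[
p_0=(e\oplus e[1]\oplus0)+[\delta,h_0]
\]
for some odd endomorphism $h_0$.

Now consider the factorization
\[
H=(E\boxtimes\mathsf K)\oplus T_{f+zz'}(G\otimes_RR')
\]
of $f+zz'$. We have $H/JH=H_0$. Lift $h_0$ to an odd endomorphism $h$ of $H$, and put
\[
e_1=\big((e\boxtimes1)\oplus0\big)+[\delta,h],\qquad v=e_1^2-e_1 .
\]
Then $e_1$ is closed and reduces to $p_0$ modulo $J$. So $v$ is null-homotopic and $v(H)\subset JH$.

The algebra $B=R'[e_1]$ is commutative and finite over $R'$, and it consists of closed endomorphisms. By the Cayley--Hamilton theorem, a power of $v$ lies in $JB$. Let $R^h$ be the henselization of the pair $(R',J)$, and put $B^h=B\otimes_{R'}R^h$. The pair $(B^h,JB^h)$ is henselian, because $B^h$ is finite over $R^h$. The pair $(B^h,JB^h+vB^h)$ is henselian too, because the two ideals have the same radical. For these facts see \cite[More on Algebra, Henselian pairs]{St}.

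Consequently the idempotent $e_1$ of $B^h/(J,v)$ lifts to an idempotent $p_1\in B^h$. In $B^h/(v)$ the elements $p_1$ and $e_1$ are idempotents which agree modulo $J$. Since $J$ lies in the Jacobson radical, they are equal. Hence $p_1-e_1\in vB^h$ is null-homotopic.

The ring $R^h$ is a filtered colimit of \'etale $R'$-algebras $R''$ with $R''/JR''=R$. The element $p_1$, and the relations $p_1^2=p_1$ and $p_1-e_1\in(v)$, are defined over one such $R''$. Put $U=\mathrm{Spec}\,R''$. The image of $p_1$ in $H\otimes_{R'}R''$ is a projective factorization of finite rank, and it is isomorphic to $q^*(E'\boxtimes\mathsf K)$.

\subsection{Proof of Proposition \ref{diag}}\label{pf:diag}

Let $Y=\widetilde X\times\widetilde X$, and let $f$ be the pullback of $w(x)-w(y)$. The pullback of $\cO_\Delta$ is $\cO_W$, where $W=\widetilde X\times_X\widetilde X$. Choose a finite projective resolution $(P,d_0)$ of $\cO_W$ and Hermitian metrics on its terms. The pullback of $\tau$ is the class
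\[
[P_{\mathrm{even}},P_{\mathrm{odd}},d_0+d_0^*]\in K^0(Y,Y\setminus W).
\]

Since $f$ annihilates $\cO_W$, there are endomorphisms $d_j$ of $P$, $j\geq1$, of homological degree $2j-1$, such that
\[
\delta_t=\sum_{j\geq0}t^jd_j\qquad\text{satisfies}\qquad\delta_t^2=tf .
\]
This is the system of higher homotopies of \cite[Theorem 7.1]{Ei}.

The augmentation $(P,\delta_1)\to\cO_W$ is an isomorphism in $\MF(Y,f)$. To see this, filter its cone by the canonical truncations of the exact complex $P\to\cO_W$. They are subfactorizations, because the $d_j$ with $j\geq1$ raise the degree. In each successive quotient one of the two structure maps is an isomorphism, so the quotient is contractible.

By Proposition \ref{index}, it remains to connect $\delta_1$ with $d_0+d_0^*$ through odd endomorphisms that are invertible where $f>0$. We use the path $\delta_1+s\delta_1^*$, with $s$ going from $0$ to $1$, followed by the path $\delta_t+\delta_t^*$, with $t$ going from $1$ to $0$. The starting point is invertible because $f\neq0$. The end point is invertible because $(P,d_0)$ is exact outside $W\subset f^{-1}(0)$. Finally, let $s,t>0$ and suppose that $(\delta_t+s\delta_t^*)x=0$. Then
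\[
tf\,|x|^2=\langle\delta_tx,\delta_t^*x\rangle=-s^{-1}|\delta_tx|^2\leq0,
\]
so $x=0$ wherever $f>0$.

\begin{thebibliography}{BRTV}

\bibitem[AH]{AH} M.~F.~Atiyah, F.~Hirzebruch, The Riemann--Roch theorem for analytic embeddings. Topology 1 (1962), 151--166.

\bibitem[Bl]{Bl} A.~Blanc, Topological K-theory of complex noncommutative spaces. Compos. Math. 152 (2016), 489--555.

\bibitem[BRTV]{BRTV} A.~Blanc, M.~Robalo, B.~To\"en, G.~Vezzosi, Motivic realizations of singularity categories and vanishing cycles. J. \'Ec. polytech. Math. 5 (2018), 651--747.

\bibitem[Br]{Br} M.~K.~Brown, Kn\"orrer periodicity and Bott periodicity. Doc. Math. 21 (2016); arXiv:1507.03329.

\bibitem[BD]{BD} M.~K.~Brown, T.~Dyckerhoff, Topological K-theory of equivariant singularity categories. Homology Homotopy Appl. 22 (2020); arXiv:1611.01931.

\bibitem[BW1]{BW1} M.~K.~Brown, M.~E.~Walker, A Chern--Weil formula for the Chern character of a perfect curved module. J. Noncommut. Geom. 14 (2020), 709--772.

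\bibitem[BW2]{BW2} M.~K.~Brown, M.~E.~Walker, Standard conjecture D for matrix factorizations. Adv. Math. 366 (2020); arXiv:1905.04626.

\bibitem[BW3]{BW3} M.~K.~Brown, M.~E.~Walker, The Hodge structure on the singularity category of a complex hypersurface. Ann. K-Theory 10 (2025), 237--277.

\bibitem[BvS]{BvS} R.-O.~Buchweitz, D.~van Straten, An index theorem for modules on a hypersurface singularity. Mosc. Math. J. 12 (2012), 237--259.

\bibitem[Ch]{Ch} Z.~Chen, $p$-curvature in non-commutative Hodge theory and the Kontsevich--Soibelman operad. arXiv:2609.26765.

\bibitem[Dy]{Dy} T.~Dyckerhoff, Compact generators in categories of matrix factorizations. Duke Math. J. 159 (2011), 223--274.

\bibitem[Ef]{Ef} A.~I.~Efimov, Cyclic homology of categories of matrix factorizations. Int. Math. Res. Not. 2018, no.~12, 3834--3869; arXiv:1212.2859.

\bibitem[Ei]{Ei} D.~Eisenbud, Homological algebra on a complete intersection, with an application to group representations. Trans. Amer. Math. Soc. 260 (1980), 35--64.

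\bibitem[He]{He} M.~Herrera, Integration on a semianalytic set. Bull. Soc. Math. France 94 (1966), 141--180.

\bibitem[J]{J} J.-P.~Jouanolou, Une suite exacte de Mayer--Vietoris en K-th\'eorie alg\'ebrique. Lecture Notes in Math. 341, Springer, 1973, 293--316.

\bibitem[KS]{KS} M.~Kashiwara, P.~Schapira, Sheaves on manifolds. Springer, 1990.

\bibitem[KKP]{KKP} L.~Katzarkov, M.~Kontsevich, T.~Pantev, Hodge theoretic aspects of mirror symmetry. Proc. Sympos. Pure Math. 78, Amer. Math. Soc., 2008, 87--174.

\bibitem[Loc]{Loc} A localized Chern character for matrix factorizations and Hirzebruch--Riemann--Roch. Preprint, arXiv:2612.50548.

\bibitem[Lod]{Lod} J.-L.~Loday, Cyclic homology. Springer, 1992.

\bibitem[LS]{LS} V.~A.~Lunts, O.~M.~Schn\"urer, Matrix factorizations and motivic measures. J. Noncommut. Geom. 10 (2016), 981--1042.

\bibitem[PT]{PT} T.~P\u{a}durariu, Y.~Toda, Topological K-theory of quasi-BPS categories of symmetric quivers with potential. arXiv:2309.08432.

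\bibitem[PP]{PP} A.~Polishchuk, L.~Positselski, Hochschild (co)homology of the second kind I. Trans. Amer. Math. Soc. 364 (2012), 5311--5368.

\bibitem[Pr]{Pr} A.~Preygel, Thom--Sebastiani and duality for matrix factorizations. arXiv:1101.5834.

\bibitem[Q]{Q} D.~Quillen, Superconnections and the Chern character. Topology 24 (1985), 89--95.

\bibitem[Sab]{Sab} C.~Sabbah, On a twisted de Rham complex, II. arXiv:1012.3818.

\bibitem[SS]{SS} J.~Scherk, J.~H.~M.~Steenbrink, On the mixed Hodge structure on the cohomology of the Milnor fibre. Math. Ann. 271 (1985), 641--665.

\bibitem[S1]{S1} D.~Shklyarov, Non-commutative Hodge structures: towards matching categorical and geometric examples. Trans. Amer. Math. Soc. 366 (2014), 2923--2974; arXiv:1107.3156.

\bibitem[S2]{S2} D.~Shklyarov, On a Hodge theoretic property of the K\"unneth map in periodic cyclic homology. J. Algebra 446 (2016), 132--153.

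\bibitem[S3]{S3} D.~Shklyarov, Matrix factorizations and higher residue pairings. Adv. Math. 292 (2016), 181--209.

\bibitem[Sho]{Sho} M.~Shoemaker, A topological Chern character for matrix factorizations. arXiv:2607.21788.

\bibitem[St]{St} The Stacks Project, \texttt{stacks.math.columbia.edu}.

\bibitem[Sw]{Sw} R.~M.~Switzer, Algebraic topology: homotopy and homology. Springer, 1975.

\end{thebibliography}

\end{document}
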